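\documentclass[10pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand\qbin[3]{\left[\begin{matrix} #1 \\ #2 \end{matrix} \right]_{#3}}
\newcommand\FF{\mathbb{F}}
\newcommand\Cl{\operatorname{Cl}}
\newcommand\St{\operatorname{St}}
\newcommand\Nm{\operatorname{Nm}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\NNN{\mathcal{N}}
\newcommand\HHH{\mathcal{H}}
\newcommand\EEE{\mathcal{E}}

\begin{document}

\title{Thompson's conjecture for the finite classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

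\begin{abstract}
Every finite simple classical group is shown to be the square of one of its conjugacy classes, as conjectured by Thompson. For unitary and orthogonal groups over small fields, this was known in general only when the group is sufficiently large. The problem reduces to multiplying classes of $GL_m(\FF_Q)$ built from one or two regular elliptic blocks, where Frobenius's formula involves only characters of hook shape. The conjecture is thereby reduced to the exceptional groups over fields with at most eight elements.
\end{abstract}

\maketitle

\section{Introduction and main result}

J.~G.~Thompson conjectured that every finite nonabelian simple group $G$ has a conjugacy class $C$ with $C^2=G$; see \cite{AH}. This holds for the alternating groups \cite{Hsu}, the sporadic groups \cite{NPC}, and the simple groups of order less than $10^6$ \cite{Karni}. For groups of Lie type there are two general results.

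\begin{theorem*}[Ellers and Gordeev \cite{EG}, building on Lev \cite{Lev}]
The conjecture holds for the simple groups $PSL_n(q)$, and for all simple groups of Lie type over fields with more than $8$ elements.
\end{theorem*}

\begin{theorem*}[Larsen and Tiep \cite{LT1,LT2}]
The conjecture holds for all sufficiently large finite simple groups.
\end{theorem*}

\noindent
The second theorem is asymptotic, and does not name the groups that it leaves out. Our goal is to remove the hypothesis on the size for all classical groups.

\begin{theorem}\label{main}
Every finite simple linear, unitary, symplectic or orthogonal group is the square of one of its conjugacy classes.
\end{theorem}

\noindent
Together with the results above and the classification of finite simple groups, this gives the following.

\begin{corollary}\label{what-remains}
A counterexample to Thompson's conjecture must be an exceptional group of Lie type over a field with at most $8$ elements.
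\end{corollary}

We do not treat these finitely many exceptional groups. The unitary and orthogonal cases of Theorem~\ref{main} are, to our knowledge, new. The symplectic case appears in a preprint of Nielsen \cite{Nielsen}, which also uses classes that stabilize two complementary maximal isotropic subspaces. Our proof does not depend on it.

Theorem~\ref{main} is deduced from two statements about $GL_m:=GL_m(\FF_Q)$, where $Q$ is any prime power. Write $\Cl(a)$ for the conjugacy class of $a$ in $GL_m$, and call $a$ \emph{regular elliptic} if its characteristic polynomial is irreducible. A \emph{transvection group} is a subgroup of one of the forms
\[
T_v:=\{1+v\psi : \psi v=0\}, \qquad T^{\phi}:=\{1+y\phi : \phi y=0\},
\]
where $v$ is a fixed nonzero column vector and $\phi$ is a fixed nonzero row vector.

\begin{theorem}\label{coset}
Let $a,b$ in $GL_m$ be regular elliptic, and let $\det g=\det a\det b$. Then $\Cl(a)\Cl(b)$ meets the coset $gT$, for every transvection group $T$.
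\end{theorem}

\begin{theorem}\label{two-block}
Let $X=a_1\oplus a_2$ and $Y=b_1\oplus b_2$, where $a_i,b_i$ in $GL_{m_i}$ are regular elliptic, $a_1$ is not conjugate to $a_2$, and $b_1$ is not conjugate to $b_2$. Assume that either $\gcd(m_1,m_2)=1$ or $\det X=\det Y=1$. Then $\Cl(X)\Cl(Y)$ contains every nonscalar matrix of determinant $\det X\det Y$.
\end{theorem}

The passage from a classical group to a Levi subgroup of type $A$ is due to Ellers and Gordeev \cite{EG}. They combine it with Lev's theorem \cite{Lev} on products of cyclic classes, which needs eigenvalues in the ground field, and over small fields there are too few suitable ones. B\"unger and Nielsen \cite{BN} need only one eigenvalue in the ground field; for matrices of size at least $3$, their theorem contains the case $m_1=1$ of Theorem~\ref{two-block}. The results here require no such eigenvalue.

The method is the one that Lewis, Reiner and Stanton \cite{LRS} used to count reflection factorizations of Singer cycles: a regular elliptic factor reduces Frobenius's formula to a sum over hooks. In their work with $q>2$, a semisimple reflection removes the hooks attached to cuspidal characters of $GL_s$ with $s\geq 2$. Here a sum over a transvection group removes them, for every $Q$, and what is left turns out to be positive.

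Section~\ref{approach} sets up the character sum, and Section~\ref{review} collects the facts on $GL_m$ that enter it. Section~\ref{values} evaluates the unipotent hook characters on arbitrary elements. Section~\ref{GL-proofs} proves Theorems~\ref{coset} and \ref{two-block}, along with two results for a single block, and Section~\ref{main-proof} deduces Theorem~\ref{main}. Some open questions appear in Section~\ref{remarks}.

\section{The character theory approach to products of classes}\label{approach}

\begin{proposition}[Frobenius]\label{Frobenius}
For $a,b,g$ in $GL_m$, the number of factorizations $g=a'b'$ with $a'\in\Cl(a)$ and $b'\in\Cl(b)$ is $|\Cl(a)|\,|\Cl(b)|\,\NNN(g)/|GL_m|$, where
\[
\NNN(g):=\sum_{\chi}\chi(a)\chi(b)\frac{\chi(g^{-1})}{\chi(1)},
\]
and the sum runs over the irreducible characters of $GL_m$.
\end{proposition}

Thus $g$ lies in $\Cl(a)\Cl(b)$ exactly when $\NNN(g)>0$. For semisimple $g$ one can usually appeal to a theorem of Gow, which we quote in the form given by Guralnick and Tiep.

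\begin{theorem}[{\cite{Gow}, \cite[Lemma 5.1]{GT}}]\label{Gow}
Suppose that $m\geq 3$, or that $m=2$ and $Q\geq4$. If $a,b$ in $SL_m(\FF_Q)$ have squarefree characteristic polynomials, then $\Cl(a)\Cl(b)$ contains every nonscalar semisimple element of $SL_m(\FF_Q)$.
\end{theorem}

\section{Review of the characters of $GL_m(\FF_Q)$}\label{review}

The facts in this section go back to Green \cite{Green}; see also \cite[Chap.~IV]{Macdonald} and \cite{Zelevinsky}. Our notation is that of \cite[\S\S 3--4]{LRS}, and $[m]:=1+Q+\cdots+Q^{m-1}$.

A cuspidal character $U$ of $GL_s$ is associated to a free Frobenius orbit of characters $\theta$ of $\FF_{Q^s}^\times$. When $s$ divides $m$, each partition $\lambda$ of $m/s$ indexes an irreducible constituent $\chi^{U,\lambda}$ of the character parabolically induced from $m/s$ copies of $U$. We say that $\chi^{U,\lambda}$ has \emph{weight} $s$. The \emph{unipotent hook characters} are $\chi_k:=\chi^{\mathbf 1,(m-k,1^k)}$ for $0\leq k\leq m-1$.

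\begin{proposition}\label{facts}
Let $a$ in $GL_m$ be regular elliptic, with eigenvalue $\alpha$.
\begin{enumerate}
\item[(i)] An irreducible character $\chi$ vanishes at $a$ unless $\chi=\chi^{U,(m/s-k,1^k)}$ for some $s,U,k$. In that case, with $\Nm$ the norm from $\FF_{Q^m}$ to $\FF_{Q^s}$,
\[
\chi(a)=(-1)^{m-\frac ms-k}\sum_{j=0}^{s-1}\theta\bigl(\Nm(\alpha)^{Q^j}\bigr),
\qquad
\chi(1)=Q^{s\binom{k+1}{2}}\qbin{\frac ms-1}{k}{Q^s}\prod_{\substack{1\leq i\leq m\\ s\nmid i}}(Q^i-1).
\]
\item[(ii)] The hook characters of weight one are the products $(\theta\circ\det)\chi_k$.
\item[(iii)] A representation of weight $s\geq2$ has no nonzero vector fixed by a transvection group.
\item[(iv)] A cuspidal character $\chi$ of $GL_m$ vanishes at $g$ unless the characteristic polynomial of $g$ is a power of an irreducible polynomial. If $\lambda\in\FF_Q^\times$ and $u$ is unipotent with $\ell$ Jordan blocks, then
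\[
\frac{\chi(\lambda u)}{\chi(1)}=\theta(\lambda)\rho_\ell,
\qquad\text{where }\rho_\ell:=\prod_{i=\ell}^{m-1}(1-Q^i)^{-1}.
\]
\end{enumerate}
\end{proposition}

Assertion (iii) is the uniqueness of cuspidal support, since the transvection groups are the unipotent radicals of the parabolic subgroups with Levi factor $GL_1\times GL_{m-1}$.

Now let $a,b$ be regular elliptic and $\det g=\det a\det b$. In each term of weight one in $\NNN(g)$, the twists by $\theta\circ\det$ cancel, as do the signs. Since $\chi_k$ is real-valued, one obtains
\begin{equation}\label{split}
\NNN(g)=(Q-1)\HHH(g)+\EEE(g),
\qquad\text{where }
\HHH(g):=\sum_{k=0}^{m-1}\frac{\chi_k(g)}{\chi_k(1)}
\end{equation}
and $\EEE(g)$ is the sum of the terms of weight at least two.

\section{Some explicit character values}\label{values}

\subsection{Unipotent hooks on arbitrary elements}
For $g$ in $GL_m$ and a monic irreducible polynomial $f$ of degree $d_f$, define $r_f$ by $\dim\ker f(g)=d_fr_f$.

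\begin{lemma}\label{hook-gf}
One has
\[
(1-t)\sum_{k=0}^{m-1}\chi_k(g)(-t)^k=\prod_f\prod_{i=0}^{r_f-1}\bigl(1-(Q^it)^{d_f}\bigr).
\]
\end{lemma}

\begin{proof}
Set $\chi_{-1}=\chi_m=0$. By Pieri's rule, $\chi_k+\chi_{k-1}$ is parabolically induced from the Steinberg character $\St$ of $GL_k$ and the trivial character of $GL_{m-k}$. The left side is therefore
\[
\sum_W(-t)^{\dim W}\St(g|_W),
\]
summed over the $g$-stable subspaces $W$. The Steinberg character vanishes off semisimple elements, so only the subspaces $W\cong\bigoplus_f(\FF_Q[x]/f)^{j_f}$ contribute. There are $\prod_f\qbin{r_f}{j_f}{Q^{d_f}}$ of these for each choice of the $j_f$, and for each of them
\[
\St(g|_W)=(-1)^{\dim W-\sum_f j_f}\prod_fQ^{d_f\binom{j_f}{2}}.
\]
Now apply the $q$-binomial theorem once for each $f$.
\end{proof}

\begin{corollary}\label{positive}
Let $m\geq2$ and $g\in GL_m$.
\begin{enumerate}
\item[(i)] If all eigenvalues of $g$ lie in $\FF_Q$, then $\HHH(g)\geq1$. If $g$ is a scalar times a unipotent element with $\ell$ Jordan blocks, then
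\[
\HHH(g)\geq 1+\frac{[\ell]-1}{Q[m-1]}.
\]
\item[(ii)] In all cases $\HHH(g)\geq\frac13$. If $Q\geq3$ and $m\geq3$, then $\HHH(g)\geq\frac34$.
\end{enumerate}
\end{corollary}

\begin{proof}
Divide the product in Lemma~\ref{hook-gf} by $1-t$ and write the quotient as $\prod_{j=1}^{m-1}(1-c_jt)$, with $|c_1|\geq|c_2|\geq\cdots$ and some $c_j$ possibly zero. Then $\chi_k(g)$ is the elementary symmetric function $e_k(c_1,\ldots,c_{m-1})$. In particular $\chi_k(1)=e_k(Q,Q^2,\ldots,Q^{m-1})$.

In case (i) all $c_j$ are nonnegative, hence so are all $\chi_k(g)$. For the second assertion of (i), keep the terms $k=0,1$, noting that $\chi_1(g)+1$ is the number of $g$-stable lines.

For (ii) we may assume that $g$ is not scalar. Every nonzero $|c_j|$ is a power of $Q$. For $i\geq1$, the number of $j$ with $|c_j|\geq Q^i$ is $\sum_\beta\max(r_\beta-i,0)$, where $\beta$ runs over the eigenvalues of $g$ in $\overline{\FF}_Q$ and $r_\beta$ is the geometric multiplicity. If exactly one summand is nonzero, the sum is at most $m-1-i$, because $g$ is not scalar. If several are, it is at most $m-2i\leq m-1-i$. Hence $|c_j|\leq Q^{m-1-j}$ for all $j$, and
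\[
|\chi_k(g)|\leq e_k(1,Q,\ldots,Q^{m-2})=Q^{-k}\chi_k(1).
\]
Using this for $k\geq2$, together with $\chi_1(g)\geq-1$, gives
\[
\HHH(g)\geq1-\frac1{Q[m-1]}-\sum_{k=2}^{m-1}Q^{-k}.
\]
The right side is at least $\frac12$ when $m=2$. When $m\geq3$ it is at least $1-\frac1{Q(Q+1)}-\frac1{Q(Q-1)}$.
\end{proof}

\subsection{Characters of higher weight on unipotent elements}
The next estimate is needed only for three small groups.

\begin{lemma}\label{weights}
Let $\chi$ have weight at least two, let $u$ be unipotent, and let $v\neq0$ be fixed by $u$. If $u$ has $\ell'$ Jordan blocks on $\FF_Q^m/\langle v\rangle$, then for all scalars $\lambda$,
\[
\frac{|\chi(\lambda u)|}{\chi(1)}\leq\frac{Q^{\ell'}-1}{Q^{m-1}-1}.
\]
\end{lemma}

\begin{proof}
The linear characters of $T_v$ are indexed by the vectors of $\FF_Q^m/\langle v\rangle$, and the stabilizer of $v$ is transitive on the nontrivial ones. By Proposition~\ref{facts}(iii), the representation is a direct sum of $Q^{m-1}-1$ eigenspaces for $T_v$, all of the same dimension. The element $\lambda u$ permutes these eigenspaces and fixes $Q^{\ell'}-1$ of them.
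\end{proof}

\section{Proofs of Theorems~\ref{coset} and \ref{two-block}}\label{GL-proofs}

\subsection{Proof of Theorem~\ref{coset}}
The case $m=1$ is trivial, so let $m\geq2$. By Proposition~\ref{facts}(iii), the element $\sum_{\tau\in T}\tau$ acts as zero in each representation of weight at least two. Hence $\sum_{\tau\in T}\EEE(g\tau)=0$. Then \eqref{split} and Corollary~\ref{positive} give
\[
\sum_{\tau\in T}\NNN(g\tau)=(Q-1)\sum_{\tau\in T}\HHH(g\tau)>0,
\]
so that $\NNN(g\tau)>0$ for some $\tau$. \qed

\subsection{Proof of Theorem~\ref{two-block}}
We first find a subspace that is nearly stable.

\begin{lemma}\label{Krylov}
Let $g\in GL_N$ and $0<k<N$. Unless the minimal polynomial of $g$ is irreducible of degree dividing $k$, there is a subspace $W$ with $\dim W=k$ and $\dim(W+gW)=k+1$.
\end{lemma}

\begin{proof}
Decompose $\FF_Q^N$ into cyclic summands according to the invariant factors of $g$, and give each summand a basis $v,gv,g^2v,\ldots$. Order the summands and concatenate their bases. The span of the first $k$ vectors works, unless the cut after the $k$th vector falls between two summands. Suppose that it does.

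If the summands do not all have the same dimension, then two of different dimensions lie on opposite sides of the cut. Move both next to the cut and exchange them. The cut now falls inside a summand.

Otherwise all invariant factors equal the minimal polynomial, whose degree $n$ divides $k$. It is reducible by hypothesis, so the first summand contains a stable subspace of dimension $d$ with $0<d<n$. Let $W$ be spanned by this subspace, by $k/n-1$ further summands, and by the first $n-d$ basis vectors of one more summand.
\end{proof}

Now let $g$ be nonscalar with $\det g=\det X\det Y$. If its minimal polynomial is irreducible of degree $d$ dividing $m_1$, then $g$ is semisimple, $d>1$, and $d$ also divides $m_2$. In this case $\det X=\det Y=1$, and Theorem~\ref{Gow} applies.

Otherwise Lemma~\ref{Krylov} allows us to assume that
\[
g=\begin{bmatrix}g_{11}&g_{12}\\g_{21}&g_{22}\end{bmatrix},
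\qquad g_{21}=w\phi,
\]
where the diagonal blocks have sizes $m_1,m_2$, and $w,\phi$ are a nonzero column and a nonzero row. Conjugation by $\left[\begin{smallmatrix}1&Z\\0&1\end{smallmatrix}\right]$ turns $g$ into
\begin{equation}\label{conj}
\begin{bmatrix}
g_{11}+Zg_{21} & g_{12}+Zg_{22}-g_{11}Z-Zg_{21}Z\\
g_{21} & g_{22}-g_{21}Z
\end{bmatrix}.
\end{equation}
We use this to adjust the two blocks in turn.

\vskip.1in\noindent{\sf The first block.}
By \eqref{conj}, we may replace $g_{11}$ by $g_{11}+y\phi$ for any column $y$. Since $g$ is invertible, the rows of $g_{11}$ together with $\phi$ span the space of all rows of length $m_1$. So $\det(g_{11}+y\phi)$ is a nonconstant affine function of $y$, and we may assume that $\det g_{11}=\det a_1\det b_1$. The matrices $g_{11}+y\phi$ now include the whole coset $g_{11}T^\phi$. By Theorem~\ref{coset}, we may therefore assume that $g_{11}=A_1B_1$ with $A_1\in\Cl(a_1)$ and $B_1\in\Cl(b_1)$.

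\vskip.1in\noindent{\sf The second block.}
The Schur complement $D:=g_{22}-g_{21}g_{11}^{-1}g_{12}$ has determinant $\det a_2\det b_2$. Apply \eqref{conj} with $Zw=0$. This leaves $g_{11}$ and $g_{21}$ unchanged, and since $Zg_{22}=ZD$, it replaces $D$ by
\[
D-g_{21}g_{11}^{-1}Zg_{22}=(1-w\psi)D,\qquad\text{where }\psi:=\phi g_{11}^{-1}Z.
\]
As $Z$ varies, $\psi$ runs through all rows with $\psi w=0$. Thus $D$ may be replaced by any element of $T_wD=D\,T_{D^{-1}w}$. By Theorem~\ref{coset}, we may assume that $D=A_2B_2$ with $A_2\in\Cl(a_2)$ and $B_2\in\Cl(b_2)$.

\vskip.1in
One now has
\[
g=\begin{bmatrix}A_1&0\\g_{21}B_1^{-1}&A_2\end{bmatrix}
\begin{bmatrix}B_1&A_1^{-1}g_{12}\\0&B_2\end{bmatrix}.
\]
The two factors have the same characteristic polynomials as $X$ and $Y$. These polynomials are squarefree, so the factors lie in $\Cl(X)$ and $\Cl(Y)$. \qed

\subsection{A single block of prime size}
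In small rank there is no room for two blocks. The next result was proved by Larsen, Taylor and Tiep \cite{LTT} for $a=b$ of order $[m]$, apart from an unspecified finite set of pairs $(m,Q)$.

\begin{proposition}\label{prime}
Let $m$ be prime, with $Q\geq4$ if $m=2$. Let $a,b$ in $SL_m(\FF_Q)$ be regular elliptic, and assume that $\Cl(a)\Cl(b)$ contains no scalar; this is automatic if $m$ is odd and $b=a$. Then every nonscalar $g$ in $SL_m(\FF_Q)$ lies in $\Cl(a)\Cl(b)$, unless $(m,Q)=(3,2)$ and $g$ is regular unipotent. In that case $g$ lies in $\Cl(a)\Cl(a^{-1})$.
\end{proposition}

\begin{proof}
Let $\alpha,\beta$ be eigenvalues of $a,b$. If a scalar $\lambda$ lies in $\Cl(a)\Cl(a)$, then $\alpha^{Q^j}=\lambda/\alpha$ for some $j$, and so $\alpha^{Q^{2j}}=\alpha$. For odd $m$ this forces $m\mid j$ and $\alpha^2=\lambda$, which is impossible. This proves the claim about $b=a$.

Since $m$ is prime, only cuspidal characters contribute to $\EEE$. By Theorem~\ref{Gow}, we may assume that $g$ is not semisimple. Proposition~\ref{facts}(iv) then gives $\EEE(g)=0$, and hence $\NNN(g)>0$, unless $g=\lambda u$ with $u$ unipotent having $\ell<m$ Jordan blocks. For such $g$,
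\[
\EEE(g)=\frac{\rho_\ell}{m}\sum_{i,j=0}^{m-1}\sum_\theta\theta\bigl(\alpha^{Q^i}\beta^{Q^j}\lambda^{-1}\bigr),
\]
where $\theta$ runs over the characters of $\FF_{Q^m}^\times$ that do not factor through the norm to $\FF_Q$. The argument of $\theta$ has norm $1$, and it differs from $1$ by hypothesis. So each inner sum equals $-(Q-1)$, and
\[
\NNN(g)=(Q-1)\bigl(\HHH(g)-m\rho_\ell\bigr)\geq(Q-1)(1-m\rho_\ell).
\]
If $m-\ell$ is odd, then $\rho_\ell<0$. If $m-\ell$ is even, then
\[
m\rho_\ell\leq\frac{m}{(Q^{m-1}-1)(Q^{m-2}-1)},
\]
which is less than $1$ unless $(m,Q)=(3,2)$. In that last case $\ell=1$ and $\lambda=1$, and replacing $b$ by $a^{-1}$ gives $\EEE(g)=\rho_1\sum_\chi|\chi(a)|^2>0$, the sum being over the cuspidal characters.
\end{proof}

\subsection{Three single blocks of composite size}
The following is used only for $Sp_8(2)$, $Sp_8(3)$ and $Sp_{12}(2)$.

\begin{proposition}\label{composite}
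Let $(m,Q)$ be $(4,2)$, $(4,3)$ or $(6,2)$, and let $a$ be regular elliptic with an eigenvalue $\alpha$ of order $[m]$. Then every nonscalar $g$ in $SL_m(\FF_Q)$ lies in $\Cl(a)\Cl(a)$ or in $\Cl(a)\Cl(a^{-1})$.
\end{proposition}

\begin{proof}
Theorem~\ref{Gow} handles semisimple $g$. Suppose next that $g$ is a scalar $\lambda$ times a transvection. The coset $\lambda T_v$ consists of $\lambda$ and of conjugates of $g$. No power $\alpha^{1+Q^j}$ equals $\pm1$, so $\lambda\notin\Cl(a)\Cl(a)$, and Theorem~\ref{coset} shows that $g\in\Cl(a)\Cl(a)$.

For all remaining $g$ we take $b=a^{-1}$ and show that $\NNN(g)>0$. Let $z(g)$ denote the order of the centralizer of $g$ in $GL_m$. By the Cauchy--Schwarz inequality, any set of characters contributes to $\EEE(g)$ at most
\begin{equation}\label{CS}
\Bigl(z(g)\sum_\chi\frac{|\chi(a)|^4}{\chi(1)^2}\Bigr)^{1/2}
\end{equation}
in absolute value. The data below come from Proposition~\ref{facts}(i). For the cuspidal characters we use $|\chi(a)|\leq m$, and find the total of $|\chi(a)|^2$ by subtraction from $z(a)=Q^m-1$.

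\vskip.1in\noindent{\sf The case $(4,2)$.}
Here $GL_4(\FF_2)\cong A_8$, and five classes remain, with $z(g)=96,16,8,12,6$. The character table \cite{Atlas} gives $\NNN(g)=\frac{15}7,\frac{10}7,\frac57,\frac54,\frac{45}{56}$, respectively.

\vskip.1in\noindent{\sf The case $(4,3)$.}
Two characters of weight two are nonzero at $a$. They have degrees $52$ and $468$, and both have $|\chi(a)|^2=4$. The cuspidal characters have degree $416$, with $\sum|\chi(a)|^2=64$.

Suppose that $g=\pm u$, where $u$ is unipotent with $\ell\leq2$ blocks. Use Lemma~\ref{weights} for the character of degree $52$, Proposition~\ref{facts}(iv) for the cuspidal characters, and \eqref{CS} for the last one:
\[
|\EEE(g)|\leq4\cdot\frac8{26}+\frac{64}{208}+\frac{4\sqrt{z(g)}}{468}.
\]
If $\ell=2$, then $z(g)\leq3888$, so $|\EEE(g)|<2.08$, while $2\HHH(g)\geq2(1+\frac3{39})>2.15$. If $\ell=1$, then $z(g)=54$, so $|\EEE(g)|<1.61<2\HHH(g)$.

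For the other $g$, applying \eqref{CS} to all the characters at once gives $|\EEE(g)|\leq0.11\sqrt{z(g)}$. If $g$ has eigenvalues $1,1,-1,-1$, then $z(g)\leq288$ and $\HHH(g)\geq1$. Otherwise $z(g)\leq72$ and $\HHH(g)\geq\frac34$. In both cases $|\EEE(g)|<2\HHH(g)$.

\vskip.1in\noindent{\sf The case $(6,2)$.}
The hook characters of weight two have degrees $217$, $4340$, $13888$, with $|\chi(a)|^2=1$. In weight three there are two each of degrees $1395$ and $11160$, with $|\chi(a)|^2=2$. The cuspidal characters have degree $9765$, with $\sum|\chi(a)|^2=46$.

Suppose that $g$ is unipotent with $\ell\leq4$ blocks. One can arrange $\ell'\leq3$ in Lemma~\ref{weights}, by letting $v$ span a Jordan block of size one when $\ell=4$. Use that lemma for the character of degree $217$, Proposition~\ref{facts}(iv) for the cuspidal characters, and \eqref{CS} for the rest:
\[
|\EEE(g)|\leq\frac7{31}+\frac{46}{465}+\frac{\sqrt{z(g)}}{480}.
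\]
If $\ell=4$, then $z(g)\leq384^2$, so $|\EEE(g)|<1.13$, while $\HHH(g)\geq1+\frac{14}{62}>1.22$. If $\ell\leq3$, then $z(g)\leq86016$, so $|\EEE(g)|<0.94<\HHH(g)$.

Finally, an element that is neither unipotent nor semisimple has $z(g)\leq576$. Then \eqref{CS} gives $|\EEE(g)|\leq\sqrt{z(g)}/150<\frac13\leq\HHH(g)$.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{main-proof}

The linear groups are covered by the theorem of Ellers and Gordeev in the Introduction. For the others we first reduce the problem to $GL_N$, and then choose a class in each family.

\subsection{Reduction to the general linear group}
Let $G$ be a quasisimple group $Sp(V)$, $SU(V)$ or $\Omega(V)$. Here $V$ is a vector space over $\FF_Q$, with $Q=q^2$ in the unitary case and $Q=q$ otherwise. In the orthogonal case with $q$ even, $\dim V$ is assumed even. Write
\[
V=V_+\oplus V_0\oplus V_-,
\]
where $V_\pm$ are maximal totally singular subspaces of dimension $N$, equipped with dual bases, and $V_0=(V_+\oplus V_-)^\perp$ is anisotropic of dimension at most $2$.

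For $X$ in $GL_N$ and an isometry $z$ of $V_0$, let $(X,z)$ be the isometry acting as $X$ on $V_+$ and as $z$ on $V_0$. On $V_-$ it acts as $X^{-\mathsf T}$, or as $\overline X^{-\mathsf T}$ in the unitary case. The elements $(X,1)$ with $\det X=1$ are products of root elements, so they lie in $G$. Let $R_\pm$ be the unipotent radical of the stabilizer of $V_\pm$.

We use the Gauss decomposition with prescribed semisimple part, which is valid over every finite field, in the case where that part is trivial.

\begin{theorem}[Ellers and Gordeev \cite{EG}; see also \cite{CEG}]\label{Gauss}
Let $P_+,P_-$ be the unipotent radicals of two opposite Borel subgroups of $G$. Every noncentral element of $G$ is conjugate to an element of $P_-P_+$.
\end{theorem}

\begin{definition}
An element $(X,z)$ of $G$ is \emph{admissible} if the eigenvalues $\xi_1,\ldots,\xi_N$ of $X$ are not eigenvalues of $z$, and satisfy
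\[
\begin{array}{lll}
\xi_i\xi_j\neq1 & \text{for all } i<j & \text{if $G$ is orthogonal},\\
\xi_i\xi_j\neq1 & \text{for all } i\leq j & \text{if $G$ is symplectic},\\
\xi_i\xi_j^q\neq1 & \text{for all } i,j & \text{if $G$ is unitary}.
\end{array}
\]
\end{definition}

Recall that a class $C$ is \emph{real} if $C=C^{-1}$.

\begin{proposition}\label{criterion}
Let $C$ be a real class of $G$ containing an admissible element $x=(X,z)$. Assume that $x$ is semisimple or that $G$ is symplectic. Suppose that every nonscalar $A$ in $SL_N(\FF_Q)$ lies in $\Cl(X)\Cl(Y)$ for some $Y$, possibly depending on $A$, such that $(Y,z^{-1})$ is an admissible element of $C$. Then $C^2$ contains $1$ and every noncentral element of $G$. Hence $G/Z(G)$ is the square of a class.
\end{proposition}

Note that $Y=X^{-1}$ is always an allowed choice, because $C$ is real.

\begin{proof}
Let $y=(Y,z')$ be any admissible element of $C$. We claim that
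\begin{equation}\label{in-class}
(Y',z')R_\pm\subset C\qquad\text{for all }Y'\in\Cl(Y).
\end{equation}
First, $(Y',z')$ lies in $C$. In the symplectic case this holds because $GL_N\subset G$. When $Y$ is semisimple, its centralizer in $GL_N$ contains elements of every determinant, so $Y'$ is conjugate to $Y$ under $SL_N(\FF_Q)$. It therefore suffices to treat $Y'=Y$.

The group $R_+$ is an extension of $\Hom(V_0,V_+)$ by a space of alternating, symmetric or skew-Hermitian matrices. The element $y$ acts on these by $M\mapsto YMz'^{-1}$ and by $M\mapsto YMY^{\mathsf T}$ (or $YM\overline Y^{\mathsf T}$), respectively. Admissibility says that neither action has the eigenvalue $1$. Hence $y$ centralizes no nontrivial element of $R_+$, and the map $r\mapsto y^{-1}r^{-1}yr$ is injective on $R_+$. It is then also surjective, so all elements of $yR_+$ are conjugate to $y$. The same argument applies to $R_-$, which proves \eqref{in-class}.

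Now let $g$ be noncentral. Apply Theorem~\ref{Gauss} to Borel subgroups that stabilize $V_+$ and $V_-$. After conjugation one has
\[
g=r_-\,(A,1)\,r_+,
\]
with $r_\pm\in R_\pm$, and with $A$ the product of a lower and an upper unitriangular matrix. In particular $\det A=1$, and $A$ is scalar only if $A=1$. Write $A=X'Y'$ with $X'\in\Cl(X)$ and $Y'\in\Cl(Y)$, taking $Y=X^{-1}$ if $A=1$. Then \eqref{in-class} shows that
\[
g=\bigl(r_-(X',z)\bigr)\cdot\bigl((Y',z^{-1})r_+\bigr)\in C^2.
\]
Lastly, $1\in C^2$ because $C$ is real.
\end{proof}

For $m\geq3$, fix a regular elliptic element $c_m$ of $SL_m(\FF_q)$ with an eigenvalue of order $[m]_q:=1+q+\cdots+q^{m-1}$. Since $[m]_q>1+q^j$ for $0\leq j<m$,
\begin{equation}\label{no-inverses}
\text{no two eigenvalues of $c_m$, equal or not, have product $1$.}
\end{equation}
In checking admissibility we also use, without further comment, that eigenvalues of regular elliptic blocks of different sizes have different degrees over $\FF_Q$.

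\subsection{The orthogonal groups}
The simple orthogonal groups in dimension at most $6$, and those in odd dimension with $q$ even, are isomorphic to linear, unitary or symplectic groups. For the remaining ones, take $x=(X,z)$ as follows.
\[
\begin{array}{l|l|l}
G & X & z\\ \hline
\Omega_7(q),\ \Omega_8^-(q) & c_3 & 1\\
\Omega^+_{2N}(q),\ N\geq4 & (1)\oplus c_{N-1} & 1\\
\Omega^-_{2N+2}(q),\ N\geq4 & (1)\oplus c_{N-1} & \text{any }z\neq1\text{ in }\Omega(V_0)\\
\Omega_{2N+1}(q),\ N\geq4,\ q\text{ odd} & (-1)\oplus c'_{N-1} & 1
\end{array}
\]
Here $c'_m$ is regular elliptic with eigenvalue $\gamma^{(q-1)/2}$, for a generator $\gamma$ of $\FF_{q^m}^\times$. It has determinant $-1$, and its eigenvalues have order $2[m]_q$, so it too satisfies \eqref{no-inverses}. In the third row, $\Omega(V_0)$ is cyclic of order $(q+1)/\gcd(2,q-1)\geq2$, and the eigenvalues of $z$ lie in $\FF_{q^2}\setminus\{1\}$. Thus in every row $\det X=1$, and $x$ is a semisimple admissible element of $G$.

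The class $C$ of $x$ is real. Indeed, exchanging the dual bases of $V_+$ and $V_-$ replaces $X$ by $X^{-\mathsf T}$, which is similar to $X^{-1}$. When $z\neq1$, a reflection of $V_0$ inverts $z$. So $x$ and $x^{-1}$ are conjugate in $O(V)$, and it is enough to see that the centralizer of $x$ maps onto $O(V)/\Omega(V)$. This centralizer contains elements $(A,1)$ with $\det A$ arbitrary, and these realize every spinor norm. It also contains a reflection: one of $V_0$ in the first row, and one of the hyperbolic plane belonging to the block $(\pm1)$ in the other rows.

It remains to check the covering hypothesis of Proposition~\ref{criterion}. In the first row it follows from Proposition~\ref{prime}, with $Y=X^{\pm1}$. In the other rows it follows from Theorem~\ref{two-block}, with $Y=X^{-1}$.

\subsection{The unitary groups}
Let $G=SU_n(q)$ with $n\geq3$, so that $N=\lfloor n/2\rfloor$ and $Q=q^2$. We always take $z=1$.

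For odd $m\geq3$, let $d_m:=c_m$. This matrix is still regular elliptic over $\FF_{q^2}$, and it satisfies $\overline{d_m}=d_m$. Its eigenvalues satisfy $\xi_i\xi_j^q\neq1$ by \eqref{no-inverses}.

For even $m\geq2$, let $d_m$ be regular elliptic in $GL_m(\FF_{q^2})$ with an eigenvalue of order $q^m+1$. It is similar to its inverse and has determinant $1$. Modulo $q^m+1$, the number $q$ has order $2m$ and $q^m\equiv-1$, so no odd power of $q$ is congruent to $-1$. Thus again $\xi_i\xi_j^q\neq1$.

Finally, let $e$ in $GL_2(\FF_{q^2})$ have an eigenvalue that generates $\FF_{q^4}^\times$. Then $e$ is not conjugate to $e^{-1}$. The eigenvalues of $e\oplus e^{-1}$ satisfy $\xi_i\xi_j^q\neq1$, since $q^4-1$ divides none of the numbers $q\pm1$, $q^3\pm1$.

Take $X$ as follows.
\[
\begin{array}{l|l|l|l}
N & X & Y & \text{covering by}\\ \hline
1\ \ (q\geq4) & (\lambda),\ \lambda\in\FF_q^\times,\ \lambda^2\neq1 & X^{-1} & \text{nothing to check}\\
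2 & d_2 & \overline X^{-\mathsf T} & \text{Proposition~\ref{prime}}\\
3 & d_3 & X & \text{Proposition~\ref{prime}}\\
4 & e\oplus e^{-1} & X^{-1} & \text{Theorem~\ref{two-block}}\\
\geq5 & d_2\oplus d_{N-2} & X^{-1} & \text{Theorem~\ref{two-block}}
\end{array}
\]
In every row $\det X\in\FF_q$, and $x=(X,1)$ is a semisimple admissible element of $G$.

The centralizer of $x$ in the full unitary group contains elements $(A,1)$ with $\det A$ arbitrary, and such an element has determinant $(\det A)^{1-q}$. Hence the class $C$ of $x$ in $G$ is also its class in the full unitary group. Exchanging the dual bases belonging to one block $a$ of $X$ replaces that block by $\overline a^{-\mathsf T}$. Do this for the blocks of odd size, which are defined over $\FF_q$. The sum of the other blocks is already similar to its inverse. It follows that $C$ is real.

For $N=2$, the same exchange shows that $(Y,1)$ lies in $C$, and it is admissible. We must also check that $\Cl(X)\Cl(Y)$ contains no scalar, which would have to be $\pm1$. If it did, an eigenvalue $\alpha$ of $d_2$ would satisfy $\alpha^q=\pm\alpha^{\pm1}$, and then $q^2+1$ would divide $2(q-1)$ or $2(q+1)$. This happens for no $q\geq2$.

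So Proposition~\ref{criterion} applies. The only simple unitary group omitted from the table is $PSU_3(3)$, which has order $6048$ and is covered by \cite{Karni}.

\subsection{The symplectic groups}
Let $G=Sp_{2N}(q)$ with $N\geq2$. Here $V_0=0$. Every element $x=(X,1)$ is real, since exchanging $V_+$ and $V_-$ replaces $X$ by $X^{-\mathsf T}$. For $q\geq4$, fix $\lambda$ in $\FF_q^\times$ with $\lambda^2\neq1$. Take $X$ as follows, with $Y=X^{\pm1}$.
\[
\begin{array}{l|l|l}
(N,q) & X & \text{covering by}\\ \hline
N=3;\ \text{ or }N=5,\ q\leq3 & c_N & \text{Proposition~\ref{prime}}\\
N\geq4,\ q\geq4 & (\lambda)\oplus c_{N-1} & \text{Theorem~\ref{two-block}}\\
N\geq7,\ q\leq3 & c_3\oplus c_{N-3} & \text{Theorem~\ref{two-block}}\\
(4,2),\ (4,3),\ (6,2) & c_N & \text{Proposition~\ref{composite}}\\
(6,3) & a_1\oplus a_2 & \text{Theorem~\ref{two-block}}
\end{array}
\]
In the last row, $a_1$ and $a_2$ have eigenvalues generating $\FF_9^\times$ and $\FF_{81}^\times$. Both satisfy \eqref{no-inverses}, and both have determinant $-1$, so $\det X=1$. Thus $x$ is admissible in every row, and Proposition~\ref{criterion} applies.

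This leaves $N=2$. The groups $Sp_4(2)'\cong PSL_2(9)$ and $PSp_4(3)\cong PSU_4(2)$ have been treated already. For $q\geq4$, take $X=\lambda J$ and $Y=X^{-1}$, where $J=\left[\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right]$. Then $x$ is admissible, and $\Cl(X)\Cl(Y)=\Cl(J)^2$. The products $J\left[\begin{smallmatrix}1&0\\t&1\end{smallmatrix}\right]$ with $t\neq0$ are nonscalar and have every trace other than $2$. The product $J\left[\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right]$ with $t\neq0,-1$ is nonscalar of trace $2$. So $\Cl(J)^2$ contains every nonscalar element of $SL_2(\FF_q)$, and Proposition~\ref{criterion} applies once more. This completes the proof of Theorem~\ref{main}. \qed

\section{Further remarks and questions}\label{remarks}

\subsection{The exceptional groups}
Theorem~\ref{Gauss} holds in every Lie type. What Proposition~\ref{criterion} really needs is a real element of a Levi subgroup with simple factors of type $A$ that acts without fixed points on the two unipotent radicals. In the exceptional groups over $\FF_2$ and $\FF_3$ such elements are scarce, and we have not carried out the analysis.

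\begin{question}
For which of the groups left by Corollary~\ref{what-remains} can a class $C$ with $C^2=G$ be found in this way?
\end{question}

\subsection{One block versus two}
One cannot expect Theorem~\ref{two-block} to hold for a single block. If $a$ is regular elliptic and $v\neq0$, then $v$ is a cyclic vector for $a$, so the characteristic polynomial of $a(1+v\psi)$ determines $\psi$. Hence $\Cl(a)\Cl(a^{-1})$ contains no transvection. This is the reason for the hypothesis on scalars in Proposition~\ref{prime}.

\begin{question}
Let $a,b$ be regular elliptic in $GL_m$, and suppose that $\Cl(a)\Cl(b)$ contains no scalar. Apart from the example in $GL_3(\FF_2)$ in Proposition~\ref{prime}, does $\Cl(a)\Cl(b)$ contain every nonscalar matrix of determinant $\det a\det b$?
\end{question}

\noindent
An affirmative answer would replace Proposition~\ref{composite} and shorten the tables in Section~\ref{main-proof}.

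\subsection{Counting the factorizations}
Our argument produces one factorization of each element, and says little about how many there are. In $GL_m$, by contrast, \eqref{split} and Lemma~\ref{hook-gf} give an exact count whenever $\EEE(g)$ vanishes.

\begin{question}
Is there a comparable formula for the number of factorizations of an element of a classical group into two elements of the classes $C$ chosen above?
\end{question}

\begin{thebibliography}{99}

\bibitem{AH} Z. Arad and M. Herzog (eds.), \emph{Products of conjugacy classes in groups}, Lecture Notes in Math. 1112, Springer, 1985.

\bibitem{BN} F. B\"unger and K. Nielsen, A matrix-decomposition theorem for $GL_n(K)$, \emph{Linear Algebra Appl.} 298 (1999), 39--50.

\bibitem{CEG} V. Chernousov, E.W. Ellers and N. Gordeev, Gauss decomposition with prescribed semisimple part: short proof, \emph{J. Algebra} 229 (2000), 314--332.

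\bibitem{Atlas} J.H. Conway, R.T. Curtis, S.P. Norton, R.A. Parker and R.A. Wilson, \emph{Atlas of finite groups}, Oxford University Press, 1985.

\bibitem{EG} E.W. Ellers and N. Gordeev, On the conjectures of J. Thompson and O. Ore, \emph{Trans. Amer. Math. Soc.} 350 (1998), 3657--3671.

\bibitem{Gow} R. Gow, Commutators in finite simple groups of Lie type, \emph{Bull. London Math. Soc.} 32 (2000), 311--315.

\bibitem{Green} J.A. Green, The characters of the finite general linear groups, \emph{Trans. Amer. Math. Soc.} 80 (1955), 402--447.

\bibitem{GT} R.M. Guralnick and P.H. Tiep, Lifting in Frattini covers and a characterization of finite solvable groups, \emph{J. Reine Angew. Math.} 708 (2015), 49--72.

\bibitem{Hsu} C.-H. Hs\"u, The commutators of the alternating groups, \emph{Sci. Sinica} 14 (1965), 339--342.

\bibitem{Karni} S. Karni, Covering numbers of groups of small order and sporadic groups, in \cite{AH}.

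\bibitem{LTT} M. Larsen, J. Taylor and P.H. Tiep, Character bounds for regular semisimple elements and asymptotic results on Thompson's conjecture, arXiv:2204.09262.

\bibitem{LT1} M. Larsen and P.H. Tiep, Uniform character bounds for finite classical groups, arXiv:2403.09046.

\bibitem{LT2} M. Larsen and P.H. Tiep, Character estimates for finite classical groups and the asymptotic Thompson conjecture, arXiv preprint, 2024.

\bibitem{Lev} A. Lev, Products of cyclic similarity classes in the groups $GL_n(F)$, \emph{Linear Algebra Appl.} 202 (1994), 235--266.

\bibitem{LRS} J.B. Lewis, V. Reiner and D. Stanton, Reflection factorizations of Singer cycles, \emph{J. Algebraic Combin.} 40 (2014), 663--691.

\bibitem{Macdonald} I.G. Macdonald, \emph{Symmetric functions and Hall polynomials}, 2nd ed., Oxford University Press, 1995.

\bibitem{NPC} J. Neub\"user, H. Pahlings and E. Cleuvers, Each sporadic finasig $G$ has a class $C$ such that $CC=G$, \emph{Abstracts Amer. Math. Soc.}, 1984.

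\bibitem{Nielsen} K. Nielsen, Products of strictly hyperbolic conjugacy classes in symplectic groups, arXiv preprint.

\bibitem{Zelevinsky} A.V. Zelevinsky, \emph{Representations of finite classical groups: a Hopf algebra approach}, Lecture Notes in Math. 869, Springer, 1981.

\end{thebibliography}

\end{document}
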